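\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage[plainpages=false]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{restated}{Theorem}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\gap}{\mathsf{gap}}
\DeclareMathOperator{\GL}{\mathsf{GL}}
\DeclareMathOperator{\SL}{\mathsf{SL}}
\DeclareMathOperator{\Sp}{\mathsf{Sp}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Sym}{\mathsf{Sym}}
\DeclareMathOperator{\Ad}{\mathsf{Ad}}
\DeclareMathOperator{\tr}{\mathsf{tr}}
\DeclareMathOperator{\isom}{\mathsf{Isom}}

\begin{document}

\title[Amalgamation of Anosov Groups]{Amalgamation of Anosov Groups without Passing to Finite Index}
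\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give conditions under which a hyperbolic graph of Anosov groups is itself Anosov, with no need to shrink the vertex groups. In particular, the double of a torsion-free Anosov group along a maximal cyclic subgroup is Anosov, which answers a question of Tholozan and Tsouvalas. We also characterize the infinite subgroups along which a double is Anosov.
\end{abstract}
\maketitle

\section{Introduction}

The virtual amalgamation theorems of Gitik~\cite{Gi}, Baker--Cooper~\cite{BC} and Mart\'inez-Pedroza--Sisto~\cite{MPS} combine two groups after replacing them by subgroups of finite index. Tholozan and Tsouvalas~\cite[Question 1.9]{TT} asked a question in which that replacement is not allowed.

\begin{problem}\label{problem}
Let $\Gamma$ be an Anosov group and $\langle w\rangle$ a maximal cyclic subgroup. Does the double $\Gamma\ast_{\langle w\rangle}\Gamma$ have an Anosov representation, possibly of larger dimension?
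\end{problem}

Let $V$ be a Euclidean space of dimension at least two. For $A\in\GL(V)$, let $\gap(A)=\sigma_1(A)/\sigma_2(A)$ be the ratio of the two largest singular values. A representation $\rho\colon\Gamma\to\GL(V)$ of a finitely generated group is \emph{Anosov} if there are $c,C>0$ with
\[\log\gap(\rho(g))\geq c|g|-C\qquad\text{for all } g\in\Gamma .\]
A group is \emph{Anosov} if it has such a representation. This covers every group with an Anosov representation into a semisimple Lie group in the sense of~\cite{La,GW}. The group $\Gamma$ is then hyperbolic, and $\rho$ has limit maps $\xi\colon\partial\Gamma\to\mathbb P(V)$ and $\xi^*\colon\partial\Gamma\to\mathbb P(V^*)$. For $p\in\partial\Gamma$, let $N_p\in\End(V)$ span the line $\xi(p)\otimes\xi^*(p)$.

\begin{definition}
A quasiconvex subgroup $H<\Gamma$ is \emph{$\rho$-polar} if there is a homogeneous polynomial $P$ of positive degree on $\End(V)$, invariant under conjugation by $\rho(H)$, with $P(N_p)\neq0$ for all $p\in\partial\Gamma\setminus\partial H$.
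\end{definition}

Cyclic subgroups are polar for every Anosov representation (Lemma~\ref{lem:polar}).

\begin{theorem}\label{main}
Let $G$ be a hyperbolic group that splits as a finite graph of groups whose edge groups are quasiconvex and separable in $G$. Suppose that $\rho\colon G\to\GL_d(\R)$ is a representation such that
\begin{enumerate}
\item the restriction of $\rho$ to each vertex group is Anosov, and
\item each edge group is $\rho$-polar in the adjacent vertex groups.
\end{enumerate}
Then $G$ is Anosov. If $\rho(G)<\GL_d(\Z)$, then $G$ has an Anosov representation into $\GL_N(\Z)$ for some $N$.
\end{theorem}

Nothing is assumed about the relative position of the images of different vertex groups, and $\rho$ may have a large kernel. For a double, $\rho$ can factor through the retraction onto one copy. In the combination theorems of Dey--Kapovich--Leeb~\cite{DKL} and Dey--Kapovich~\cite{DK}, by contrast, the factors must be given in a suitable position. Free products of Anosov groups are Anosov by Danciger--Gu\'eritaud--Kassel~\cite{DGK}, and so are cubulated hyperbolic groups by~\cite{DFWZ}.

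For Problem~\ref{problem}, the strongest earlier result is due to Dey and Tsouvalas~\cite{DeT}, who extended a special case from~\cite{DGK}. They show that $\Gamma'\ast_{\langle w\rangle}\Gamma'$ is Anosov for some finite index subgroup $\Gamma'<\Gamma$ containing $w$. When $\Gamma'\neq\Gamma$, this group has infinite index in the double. The double itself was known to be linear~\cite{TT}, and Douba and Tsouvalas~\cite{DT3} extended linearity to transverse groups. A subgroup of $\GL_d(\R)$ is \emph{transverse} if $\gap$ is a proper function on it and its limit flags are pairwise transverse. Anosov subgroups are transverse, and their elements of infinite order are biproximal.

\begin{corollary}[Cyclic Doubles]\label{cor:cyclic}
Let $\Gamma<\GL_d(\R)$ be torsion-free and transverse, and let $\langle w\rangle$ be a maximal cyclic subgroup with $w$ biproximal. Then $\Gamma\ast_{\langle w\rangle}\Gamma$ has a discrete and faithful representation into $\SL_N(\R)$, where $N=\frac12d^4(d^4+1)+1$. If $\Gamma$ is an Anosov subgroup, this representation is Anosov.
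\end{corollary}

This answers Problem~\ref{problem} for torsion-free groups. The next statement decides every double along an infinite subgroup. It shows that, in the presence of torsion, the only obstruction for an infinite cyclic subgroup is a failure of almost malnormality.

\begin{corollary}[Characterization of Anosov Doubles]\label{cor:doubles}
Let $H$ be an infinite subgroup of an Anosov group $\Gamma$. Then $\Gamma\ast_H\Gamma$ is Anosov if and only if $H$ is quasiconvex, almost malnormal, and $\rho$-polar for some Anosov representation $\rho$ of $\Gamma$.
\end{corollary}

\begin{corollary}[Cyclic Splittings]\label{cor:splittings}
Let $G$ be a torsion-free hyperbolic group that splits as a finite graph of groups with cyclic edge groups. Then $G$ is Anosov if and only if it has a representation that is Anosov on every vertex group.
\end{corollary}

For instance, a torsion-free hyperbolic HNN extension $\langle\Gamma,t\mid twt^{-1}=w'\rangle$ is Anosov exactly when $w$ and $w'$ have conjugate images under some Anosov representation of $\Gamma$.

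\begin{corollary}[Totally Geodesic Doubles]\label{cor:geodesic}
Let $M$ be a closed negatively curved locally symmetric manifold, and let $M'\subset M$ be an embedded, closed, connected, totally geodesic submanifold of positive dimension. Then $\pi_1M\ast_{\pi_1M'}\pi_1M$ is Anosov.
\end{corollary}

\begin{corollary}[Graphs of Superrigid Lattices]\label{cor:rigid}
Let $G$ be a torsion-free hyperbolic group that splits as a finite graph of groups with infinite quasiconvex edge groups, each vertex group being a uniform lattice in some $\Sp(n,1)$, $n\geq2$, or in $\mathsf F_4^{-20}$. Suppose that in each adjacent vertex group, every edge group is either cyclic or the full stabilizer of a totally geodesic subspace on which it acts cocompactly. Then $G$ is Anosov if and only if it is linear.
\end{corollary}

Three families have been proposed as candidates for linear groups with no Anosov, or no discrete, embedding: amalgams of quaternionic lattices along conjugate cyclic subgroups~\cite{DeT}, doubles of closed quaternionic hyperbolic manifolds along embedded totally complex submanifolds~\cite{DT2}, and doubles of negatively curved locally symmetric manifolds along closed geodesics~\cite{DT3}. Corollaries~\ref{cor:splittings}, \ref{cor:geodesic} and~\ref{cor:cyclic} rule out these three families.

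The plan of the proof comes from~\cite{MPS}. There, a minimal decomposition of an element of the amalgam has bounded Gromov products at its corners, and a local-to-global principle applies once separability has made all the pieces long. We cannot discard short pieces. Instead we keep the minimal decomposition and insert at every corner a reflection of very large norm that centralizes the edge group. The local-to-global principle is then Birkhoff's contraction of cones.

The deformation is a bending in the sense of Johnson--Millson~\cite{JM}, and the sign conditions on the reflections are modelled on Vinberg's~\cite{Vi}. Passing to a symmetric square to obtain an invariant cone is standard; compare~\cite{DGK}. Linearity of doubles was proved in~\cite{DT2}, following Shalen~\cite{Sh}, using a matrix coefficient that detects the edge group and a transcendental parameter. Related estimates for free products appear in~\cite{TW,Ts}.

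\section{Preliminaries}

\subsection{Anosov Representations}

An Anosov representation $\rho$ of $\Gamma$ has finite kernel. Its limit maps are continuous and equivariant, and have the following properties~\cite{GW,GGKW,KLP,BPS}.
\begin{enumerate}
\item[(F1)] The line $\xi^*(q)$ annihilates $\xi(p)$ if and only if $p=q$.
\item[(F2)] If $g_j\to p$ and $g_j^{-1}\to q$ in $\Gamma\cup\partial\Gamma$, then every limit of $\rho(g_j)/\|\rho(g_j)\|$ lies in the line $\xi(p)\otimes\xi^*(q)$.
\end{enumerate}
Duals, tensor products and restrictions to quasiconvex subgroups of Anosov representations are Anosov, and (F2) identifies their limit maps. Thus $\Ad\rho=\rho\otimes\rho^*$ has limit map $p\mapsto[N_p]$. If $\rho$ preserves a nondegenerate symmetric bilinear form $b$, then $\xi^*(p)=b(\xi(p),\cdot)$. We use the identity $\gap(A)=\|A\|^2/\|\wedge^2A\|$. When only vanishing is at issue, we do not distinguish a line from a vector spanning it.

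If $H,H'$ are quasiconvex subgroups of a hyperbolic group, then $H\cap H'$ is quasiconvex and $\partial(H\cap H')=\partial H\cap\partial H'$. Also, $H\cap gHg^{-1}$ is infinite for only finitely many double cosets $HgH$; see~\cite{GMRS}.

\subsection{Polar Subgroups}

\begin{lemma}\label{lem:polar}
Let $\rho$ be an Anosov representation of $\Gamma$, and let $H'<H<\Gamma$ be quasiconvex.
\begin{enumerate}
\item If $H$ is cyclic, then it is $\rho$-polar.
\item If $H'$ is $\rho$-polar in $H$ and $H$ is $\rho$-polar in $\Gamma$, then $H'$ is $\rho$-polar in $\Gamma$.
\item Suppose that $\rho$ preserves a nondegenerate symmetric form $b$, and that $H$ fixes a vector $z$ with $b(z,\xi(p))\neq0$ for all $p\notin\partial H$. Then $H$ is $\rho$-polar.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $H=\langle w\rangle$ is infinite, take $P(A)=\tr(A\rho(w))$. By (F1), $P(N_p)=0$ only if $wp=p$. If $H$ is finite, take an invariant positive definite quadratic form. (2) Add even powers of the two polynomials, chosen to have the same degree. (3) Take $P(A)=b(z,Az)$.
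\end{proof}

From now on, unless stated otherwise, $G$ is a hyperbolic group acting on a tree $T$ without inversions, with finite quotient and quasiconvex edge stabilizers. The vertex stabilizers are then quasiconvex~\cite[Proposition 1.2]{Bo}, and we regard their boundaries as subsets of $\partial G$. A representation of $G$ is \emph{adapted to $T$} if it satisfies conditions (1) and (2) of Theorem~\ref{main}.

\begin{lemma}[Orthogonal Model]\label{lem:model}
Let $\rho$ be adapted to $T$. There are a representation $\zeta\colon G\to\GL(Z)$ preserving a nondegenerate symmetric form $b$, and an equivariant family of vectors $z_f\in Z$ indexed by the edges of $T$, with the following properties. The representation $\zeta$ is Anosov on each vertex stabilizer, with limit map denoted by $n$. If $x$ is an endpoint of $f$ and $p\in\partial G_x$, then
\[ b(z_f,n(p))=0\iff p\in\partial G_f .\]
If $\rho$ is integral, then $\zeta$, $b$ and the $z_f$ can be taken integral.
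\end{lemma}
\begin{proof}
Taking powers, find an integer $k\geq 1$ such that all the polynomials witnessing polarity have degree $k$. For $f$ in a set of orbit representatives, let $P_f$ be the sum of the squares of a basis of the $G_f$-invariant homogeneous polynomials of degree $k$. If $\rho$ is integral, this basis can be chosen with integer coefficients.

Put $Z=\End(\R^d)^{\otimes 2k}$ and $\zeta=(\Ad\rho)^{\otimes 2k}$, and let $b$ be the tensor power of the trace form. Then $n(p)=[N_p^{\otimes 2k}]$. There is a unique symmetric tensor $z_f$ with $P_f(A)=b(z_f,A^{\otimes 2k})$, and it is fixed by $G_f$. In the integral case it is rational, and we rescale it. Extend the family equivariantly.

By construction $b(z_f,n(p))\neq0$ for $p\notin\partial G_f$. If $p\in\partial G_f$, choose $h_j\in G_f$ with $h_j^{-1}\to p$. Then $\zeta(h_j)z_f/\|\zeta(h_j)\|\to0$, so $b(z_f,n(p))=0$ by (F2).
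\end{proof}

\subsection{Subgroups of Finite Index}

\begin{lemma}[Separable Edge Groups]\label{lem:separable}
Let $\rho$ be adapted to $T$. Suppose that for every edge $f$ and endpoint $x$ of $f$, either $G_f$ is the stabilizer of $\partial G_f$ in $G_x$, or $G_x$ is torsion-free and $G_f$ is cyclic. Then the edge stabilizers are separable in $G$.
\end{lemma}
\begin{proof}
We first show that each $g\in G_x\setminus G_f$ lies outside some finite index subgroup of $G$ containing $G_f$.

Suppose $g\,\partial G_f\neq\partial G_f$. Then $\zeta(g)z_f\neq z_f$ by Lemma~\ref{lem:model}. The entries of $\zeta(G)$ and of $z_f$ generate a finitely generated ring, and such a ring is residually finite. So the stabilizer of $z_f$ modulo a suitable ideal of finite index works.

Otherwise $G_x$ is torsion-free and $G_f$ is cyclic. If $G_f$ is trivial, then $\rho(g)\neq1$, and we use the residual finiteness of $\rho(G)$. If not, there is $w$ with $g\in\langle w\rangle$ and $G_f=\langle w^k\rangle$. It suffices to find a finite quotient of $G$ in which $k$ divides the order of $w$.

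The matrix $\rho(w)$ has an eigenvalue $\lambda$ with $|\lambda|\neq1$. Consider the ring generated by the entries of $\rho(G)$, by $\lambda^{\pm1}$, and by the coordinates of a $\lambda$-eigenvector having one coordinate equal to $1$. It maps to $\mathcal O_K[1/m]$, for some number field $K$ and integer $m$, so that the image $\lambda'$ of $\lambda$ is not a root of unity. By Chevalley's theorem~\cite[Th\'eor\`eme 1]{Ch}, there is an integer $m'$ prime to $m$ such that every power of $\lambda'$ congruent to $1$ modulo $m'$ lies in $\langle\lambda'^k\rangle$. Reduction modulo $m'$ gives the required quotient.

Now let $\gamma\in G\setminus G_e$, and consider the geodesic edge path from $e$ to $\gamma e$. By the first part, there is a finite index normal subgroup $G_1$ such that this path projects to a path without backtracking in the finite graph $T/G_1$. Since free groups are residually finite, the projection lifts to an embedded path in a finite cover $T/G_2$, with $G_2<G_1$ of finite index. Thus $\gamma e\notin G_2e$. If $G_3$ is the normal core of $G_2$ in $G$, then $G_3G_e$ contains $G_e$ and not $\gamma$.
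\end{proof}

The two steps of the next lemma are known; compare~\cite{HW} and~\cite{DT1}.

\begin{lemma}[Malnormal Reduction]\label{lem:reduction}
It suffices to prove Theorem~\ref{main} when every edge stabilizer is almost malnormal in $G$.
\end{lemma}
\begin{proof}
For an edge $e$, separability gives a finite index subgroup that contains $G_e$ and misses the finitely many nontrivial double cosets $G_egG_e$ with $G_e\cap gG_eg^{-1}$ infinite. Let $G_0$ be the intersection of the normal cores of these subgroups, over representatives of the orbits of edges. The action of $G_0$ satisfies the hypotheses of the theorem and has almost malnormal edge stabilizers.

Let $\theta$ be an Anosov representation of $G_0$. The tensor induced representation of $G$ restricts on $G_0$ to the tensor product of the representations $\theta(\gamma^{-1}\cdot\gamma)$, where $\gamma$ runs over a transversal. Hence it is Anosov. It is integral if $\theta$ is.
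\end{proof}

\subsection{Nested Cones}

\begin{lemma}[Local-to-Global]\label{lem:birkhoff}
For $i=1,2$, let $D_i'\subset D_i$ be nonzero closed convex cones in a Euclidean space $U$, containing no line, with $D_i'\setminus\{0\}$ in the interior of $D_i$. There are $c,C>0$ with the following property. If $M_1,\dots,M_k\in\GL(U)$ and $i_0,\dots,i_k\in\{1,2\}$ satisfy $M_jD_{i_j}\subset D'_{i_{j-1}}$ for all $j$, then
\[\log\gap(M_1\cdots M_k)\geq c\Big(k+\sum_j\log\gap(M_j)\Big)-C .\]
\end{lemma}
\begin{proof}
Write $M=M_1\cdots M_k$. Choose $\delta>0$ so that $D_i$ contains the closed $\delta$-ball about each unit vector of $D_i'$. Choose linear forms $\varphi_i$ with $\varphi_i(u)\geq\|u\|$ on $D_i$. For unit vectors $u\in D'_{i_j}$ and $y\in U$, both $M_j(u\pm\delta y)$ lie in $D_{i_{j-1}}$. Hence
\[2\delta\|M_jy\|\leq\|M_j(u+\delta y)\|+\|M_j(u-\delta y)\|\leq2\varphi_{i_{j-1}}(M_ju).\]
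So $\|M_ju\|\geq c_1\|M_j\|$ for a constant $c_1\in(0,1)$, and therefore $\|M\|\geq c_1^k\prod\|M_j\|$. As $\|\wedge^2\cdot\|$ is submultiplicative,
\[\log\gap(M)\geq\sum_j\log\gap(M_j)-2k|\log c_1| .\]

The set $\mathbb P(D_i')$ has finite diameter in the Hilbert metric of $\mathbb P(D_i)$. By Birkhoff's theorem~\cite{Bi}, every $M_j$ contracts the Hilbert metrics by a uniform factor $\kappa<1$. Thus $\mathbb P(MD_{i_k})$ has Hilbert diameter $O(\kappa^k)$. It lies in the compact set $\mathbb P(D'_{i_0})$, so its angular diameter is also $O(\kappa^k)$. Evaluating $\wedge^2M$ on a fixed basis of $U$ inside $D_{i_k}$ gives $\|\wedge^2M\|=O(\kappa^k\|M\|^2)$, that is,
\[\log\gap(M)\geq k|\log\kappa|-C_1 .\]
Take a convex combination of the last two displayed inequalities, with small weight on the first.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

By Lemma~\ref{lem:reduction}, what remains of Theorem~\ref{main} is the following statement.

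\begin{restated}
Suppose that the edge stabilizers of $T$ are separable and almost malnormal in $G$. If $G$ has a representation adapted to $T$, then $G$ has an Anosov representation, which can be taken integral if the given one is.
\end{restated}

We argue by induction on the number of orbits of edges. If $T$ is a point there is nothing to prove. Otherwise fix an edge $e$ and put $H=G_e$. Let $S$ be the component containing $e$ of the union of the edges in $Ge$. Its stabilizer $G_S$ acts transitively on the edges of $S$. Take $\zeta$, $b$ and $z_f$ from Lemma~\ref{lem:model}, and put $z=z_e$.

Let $G'<G$ be a finite index subgroup containing $H$, to be chosen later, and let $\Omega=G/G'$. Let $\tau$ be the natural representation of $G$ on
\[U=\Sym^2Z\oplus\R^\Omega .\]
We write $y^2$ for $y\otimes y$, and $\varepsilon_\omega$ for the standard basis vectors of $\R^\Omega$. Since $\|\zeta(g)\|\geq1$, we have $\|\tau(g)\|=\|\zeta(g)\|^2$ and $\gap\tau(g)\geq\min\{\gap\zeta(g),\|\zeta(g)\|^2\}$. So $\tau$ is Anosov on each vertex stabilizer, with limit map $p\mapsto n(p)^2$.

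Define a $\tau$-invariant symmetric form $Q$ on $U$ by making the two summands orthogonal and setting
\[Q(y^2,y'^2)=b(y,y')^2,\qquad
Q(\varepsilon_\omega,\varepsilon_{\omega'})=\begin{cases}1&\text{if }\omega\neq\omega',\\-b(z,z)^2&\text{if }\omega=\omega'.\end{cases}\]
Let $E$ be the standard scalar product of $\R^\Omega$, extended by zero on $\Sym^2Z$. For large $t$ the form $Q_t=tQ-2E$ is nondegenerate. The vector $v=z^2+\varepsilon_{G'}$ is fixed by $H$ and satisfies $Q(v,v)=0$, so $Q_t(v,v)=-2$. Hence
\[r(u)=u+Q_t(v,u)\,v\]
is a reflection that preserves $Q_t$ and commutes with $\tau(H)$.

Put $r_{ge}=\tau(g)r\tau(g)^{-1}$. For vertices $x,y$ of $T$, let $R(x,y)$ be the ordered product of the $r_f$ over the edges $f\in Ge$ crossed by the geodesic from $x$ to $y$. The $r_f$ are involutions, so $R(x,y)R(y,y')=R(x,y')$. It follows that
\[\theta_x(g)=R(x,gx)\,\tau(g)\]
is a representation of $G$ preserving $Q_t$. It agrees with $\tau$ on $G_x$, and $R(x,y)$ conjugates $\theta_y$ to $\theta_x$.

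\begin{claim}(Lemmas~\ref{lem:anosov} and~\ref{lem:vertex} below). For a suitable $G'$ and all large $t$, the following holds for each endpoint $x$ of $e$. The restriction of $\theta_x$ to $G_S$ is Anosov, and $G_x$ is $\theta_x$-polar in $G_S$.
\end{claim}

\subsection*{Deduction of the theorem from the claim.}
Take $t$ to be a large integer, and let $\theta$ be one of the conjugate representations $\theta_x$. If $\zeta$, $b$ and $z$ are integral, then $\theta$ preserves the lattice of integral vectors of $U$. Let $T'$ be obtained from $T$ by collapsing the edges in $Ge$. It has fewer orbits of edges, so it is enough to show that $\theta$ is adapted to $T'$.

Let $y$ be a vertex of $T$ and $f$ an edge at $y$. On $G_y$ the representation $\theta$ is conjugate to $\tau$, so it is Anosov. The vector $z_f^2$ is fixed by $\tau(G_f)$, and $Q_t(z_f^2,n(p)^2)=t\,b(z_f,n(p))^2$. By Lemma~\ref{lem:polar}(3), $G_f$ is $\theta$-polar in $G_y$.

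Each vertex stabilizer of $T'$ is either some $G_y$, with $y$ on no edge of $Ge$, or a conjugate of $G_S$. The first kind has just been treated. On $G_S$, the representation $\theta$ is Anosov by the claim. If $y\in S$, then $y$ is a $G_S$-translate of an endpoint of $e$, so $G_y$ is $\theta$-polar in $G_S$. By Lemma~\ref{lem:polar}(2), so is $G_f$ for every edge $f$ at $y$. This completes the induction. \qed

\subsection*{Proof of the Claim.}
If $S=e$, then $G_S=G_x$ and the claim is clear. Assume that $S$ has more than one edge.

For each endpoint $x$ of $e$, fix one or two elements $s\in G_S$ such that the edges $se$ represent the $G_x$-orbits of edges of $S$ at $x$. In each double coset $HmG_{se}\subset G_x$ with $mse\neq e$, choose an element $m$ of minimal word length in $G_x$. We call the products $a=ms$ \emph{turns}. No turn lies in $H$, and every other edge of $S$ that meets $e$ has the form $hae$ with $h\in H$ and $a$ a turn.

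Let $\Lambda\subset Z$ be the compact set of unit vectors spanning the lines $n(p)$, $p\in\partial H$. Say that a sequence $(g_j)$ \emph{has type} $(y,y')$ if $\|\zeta(g_j)\|\to\infty$ and $\zeta(g_j)/\|\zeta(g_j)\|$ converges to a nonzero multiple of the map $u\mapsto b(y',u)\,y$. In that case
\begin{equation}\label{eq:limit}
\tau(g_j)/\|\tau(g_j)\|\longrightarrow\big(u\mapsto\lambda\,Q(y'^2,u)\,y^2\big)\qquad\text{for some }\lambda>0 .
\end{equation}

\begin{lemma}[Minimal Turns are Transverse]\label{lem:turns}
\leavevmode
\begin{enumerate}
\item Every sequence of distinct elements of $H$ has a subsequence of type $(y,y')$ with $y,y'\in\Lambda$.
\item Every sequence of distinct turns has a subsequence of type $(y,y')$, where neither $b(y,\cdot)$ nor $b(y',\cdot)$ has a zero on $\Lambda\cup\{z\}$.
\item If $a$ is a turn and $y,y'\in\Lambda$, then $b(y,\zeta(a)y')$, $b(z,\zeta(a)y)$ and $b(y,\zeta(a)z)$ are nonzero.
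\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is (F2). For (3), the edges $e$ and $ae$ share a vertex $x$. By almost malnormality, $\partial G_e$ and $\partial G_{ae}$ are disjoint subsets of $\partial G_x$. The vectors in $\zeta(a)\Lambda$ span the lines of $n(\partial G_{ae})$, and $\zeta(a)z=z_{ae}$. Now apply (F1) and Lemma~\ref{lem:model}.

For (2), pass to a subsequence $a_j=m_js$ with $x$ and $s$ fixed, $m_j\to p$ and $m_j^{-1}\to q$. Suppose $p\in\partial H$. By quasiconvexity, the geodesics from $1$ to $m_j$ in $G_x$ pass within bounded distance of elements $h_j\in H$ with $|h_j|\to\infty$. Then $|h_j^{-1}m_j|<|m_j|$ for large $j$, contradicting minimality. So $p\notin\partial H$, and likewise $q\notin\partial G_{se}$. By (F2), a subsequence has type $(n(p),\zeta(s)^{-1}n(q))$. The nonvanishing follows from (F1) and Lemma~\ref{lem:model}, applied to the edges $e$ and $se$ at $x$.
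\end{proof}

By part (2), $|b(z,\zeta(a)z)|\to\infty$ as $a$ leaves finite sets of turns. Since $H$ is separable, we can choose $G'$ so that
\begin{equation}\label{eq:choice}
|b(z,\zeta(a)z)|>|b(z,z)|\qquad\text{for every turn }a\in G' .
\end{equation}
We fix this $G'$. The next two lemmas use only Lemma~\ref{lem:turns} and~\eqref{eq:choice}. Consider the compact set
\[A=\{v\}\cup\{y^2:y\in\Lambda\}\subset U .\]
The following estimate plays the role of the bound on Gromov products in~\cite{MPS}.

\begin{lemma}[Bounded Cancellation]\label{lem:gromov}
There is $c_0>0$ such that $Q(u,\tau(a)u')\geq c_0\|\tau(a)\|$ for all $u,u'\in A$ and all turns $a$.
\end{lemma}
\begin{proof}
We have $Q(v,\tau(a)v)=b(z,\zeta(a)z)^2+1$ if $a\notin G'$, and $Q(v,\tau(a)v)=b(z,\zeta(a)z)^2-b(z,z)^2$ if $a\in G'$. Both are positive, the second by~\eqref{eq:choice}. For the other pairs $(u,u')$, the number $Q(u,\tau(a)u')$ is the square of one of the numbers in Lemma~\ref{lem:turns}(3). So for each turn it has a positive minimum on $A\times A$.

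If the lemma failed, the quotient of this minimum by $\|\tau(a)\|$ would tend to zero along a sequence of distinct turns. Pass to a subsequence as in Lemma~\ref{lem:turns}(2). By~\eqref{eq:limit}, $Q(u,\tau(a_j)u')/\|\tau(a_j)\|$ converges uniformly on $A\times A$ to $\lambda Q(u,y^2)Q(y'^2,u')$. This function is continuous and positive, a contradiction.
\end{proof}

For $h\in H$ put $K(h)=r\tau(h)$. Since $h$ fixes $v$,
\begin{equation}\label{eq:K}
K(h)u=\tau(h)u+tQ(v,u)\,v-2E(v,u)\,v .
\end{equation}
The first two terms can have the same size, and then $K(h)$ need not have a large singular value gap. What saves the argument is that they cannot cancel.

\begin{lemma}[Invariant Cones]\label{lem:cones}
There are cones $D_i'\subset D_i$ as in Lemma~\ref{lem:birkhoff} and $\delta>0$, all independent of $t$, such that:
\begin{enumerate}
\item $Q(v,u)\geq\delta\|u\|$ for $u\in D_2$;
\item $\tau(a)D_1\subset D_2'$ for every turn $a$;
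\item if $t$ is large, then $K(h)D_2\subset D_1'$ for every $h\in H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\hat A$ be the convex hull of $A$, and let $\hat A_\epsilon$ be its closed $\epsilon$-neighborhood. The linear form with $y^2\mapsto\|y\|^2$ and $\varepsilon_\omega\mapsto1$ is positive on $\hat A$. Choose $\epsilon>0$ so that it is positive on $\hat A_\epsilon$. By Lemma~\ref{lem:gromov} we may also arrange that
\[Q(u,\tau(a)u')\geq\tfrac12c_0\|\tau(a)\|\qquad\text{for all }u\in A,\ u'\in\hat A_\epsilon\text{ and all turns }a .\]
Let $D_1$ and $D_1'$ be the cones over $\hat A_\epsilon$ and $\hat A_{\epsilon/2}$. As $\hat A_\epsilon$ is bounded, there is $\delta>0$ such that $\tau(a)D_1$ lies in
\[D_2'=\{u':Q(u,u')\geq2\delta\|u'\|\text{ for all }u\in A\}\]
for every turn $a$. Define $D_2$ in the same way with $\delta$ in place of $2\delta$. These cones satisfy the hypotheses of Lemma~\ref{lem:birkhoff}, and (1) and (2) hold.

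Put $\eta=\delta\epsilon/2$. By Lemma~\ref{lem:turns}(1) and~\eqref{eq:limit}, for all but finitely many $h\in H$ there are $\mu>0$ and $y,y'\in\Lambda$ such that $\tau(h)$ is within $\eta\mu$ of the map $u\mapsto\mu\,Q(y'^2,u)\,y^2$. For the finitely many other $h$, put $\mu=0$ and omit this term. By~\eqref{eq:K}, for every unit vector $u\in D_2$,
\[K(h)u=\mu\,Q(y'^2,u)\,y^2+tQ(v,u)\,v+u_0,\qquad\|u_0\|\leq\eta\mu+C_0,\]
where $C_0$ is independent of $h$, $u$ and $t$. The coefficients of $y^2$ and $v$ are nonnegative, and their sum $\nu$ is at least $\delta(\mu+t)$. If $t\geq C_0/\eta$, then $\|u_0\|\leq\eta(\mu+t)\leq\nu\epsilon/2$. Hence $K(h)u\in\nu\hat A_{\epsilon/2}$.
\end{proof}

We fix a large $t$ from now on, and constants may depend on it. Let $f_1,\dots,f_k$ be a geodesic edge path in $S$, with $f_1=\gamma e$ and $f_k=ge$ for given $\gamma,g\in G_S$. Starting from $\gamma_1=\gamma$, choose inductively $h_i\in H$ and turns $a_i$ such that $\gamma_{i+1}=\gamma_ih_ia_i$ satisfies $\gamma_{i+1}e=f_{i+1}$. Put $h_k=\gamma_k^{-1}g\in H$. Then $g=\gamma h_1a_1\cdots a_{k-1}h_k$, and
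\begin{equation}\label{eq:product}
r_{f_1}\cdots r_{f_k}\tau(g)=\tau(\gamma)\,K(h_1)\tau(a_1)K(h_2)\cdots\tau(a_{k-1})K(h_k).
\end{equation}

\begin{lemma}\label{lem:anosov}
If $x$ is an endpoint of $e$, then $\theta_x$ is Anosov on $G_S$.
\end{lemma}
\begin{proof}
Given $g\in G_S$, apply~\eqref{eq:product} to the path from $e$ to $ge$, with $\gamma=1$. The geodesic from $x$ to $gx$ crosses the same edges, except perhaps the first and the last. Since $r_{ge}\tau(g)=\tau(g)r$, the matrix $\theta_x(g)$ differs from the product in~\eqref{eq:product} by at most one factor $r$ on each side.

Multiplication by $r$ changes $\log\gap$ by a bounded amount, and $\log\gap$ is nonnegative. So Lemmas~\ref{lem:cones} and~\ref{lem:birkhoff} give $c,C>0$ with
\begin{equation}\label{eq:gap}
\log\gap\theta_x(g)\geq c\Big(k+\sum_i\log\gap\tau(h_i)+\sum_i\log\gap\tau(a_i)\Big)-C .
\end{equation}
The representation $\tau$ is Anosov on the stabilizers of both endpoints of $e$, and there are finitely many elements $s$. Hence the word length in $G_S$ of each $h_i$ or $a_i$ is at most a constant times $1+\log\gap\tau(\cdot)$. As $g=h_1a_1\cdots h_k$, the expression in parentheses is at least a positive constant times $|g|$.
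\end{proof}

\begin{lemma}\label{lem:vertex}
If $x$ is an endpoint of $e$, then $G_x$ is $\theta_x$-polar in $G_S$.
\end{lemma}
\begin{proof}
Let $\xi$ be the limit map of $\theta_x$ on $G_S$. Let $\ell$ be the linear form on $U$ that vanishes on $\Sym^2Z$ and has $\ell(\varepsilon_\omega)=1$ for all $\omega$. It is $\tau$-invariant, so its $Q_t$-dual vector is fixed by $\theta_x(G_x)$. It vanishes on $\xi(\partial G_x)$. By Lemma~\ref{lem:polar}(3), it suffices to show that $\ell(\xi(p))\neq0$ for $p\in\partial G_S\setminus\partial G_x$.

For $u\in D_2$, Lemma~\ref{lem:cones}(1) gives
\[\ell(ru)=\ell(u)+tQ(v,u)-2E(v,u)\geq\|u\|,\]
provided $t$ was chosen large enough. So for some $c_2>0$ the finitely many cones $\tau(s)rD_2$ lie in the closed cone $\Delta=\{u:\ell(u)\geq c_2\|u\|\}$.

Let $g\in G_S\setminus G_x$. Multiplying on the left by an element of $G_x$, we may assume that the geodesic from $x$ to $gx$ begins with one of the edges $se$. Append $ge$ to this geodesic if it is not already the last edge, and apply~\eqref{eq:product} with $\gamma=s$. Multiplying $g$ on the left by $sh_1^{-1}s^{-1}\in G_x$ replaces $K(h_1)$ by $r$ in the product. So by Lemma~\ref{lem:cones}, each coset $G_xg\neq G_x$ contains an element $g'$ such that $\theta_x(g')$ or $\theta_x(g')r$ maps $D_2$ into $\Delta$.

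Now let $g_j\to p\notin\partial G_x$, and write $g_j=m_jg_j'$ with $m_j\in G_x$ and $g_j'$ as above. The sequence $g_j'$ is unbounded, so we may assume $g_j'\to p'\in\partial G_S$. By (F2), a subsequence of the normalized matrices $\theta_x(g_j')$, possibly multiplied by $r$ on the right, converges to a map with image $\xi(p')$. This map sends $D_2$ into $\Delta$, and it does not vanish on $D_2$, which has nonempty interior. Therefore $\ell(\xi(p'))\neq0$, and in particular $p'\notin\partial G_x$.

If $(m_j)$ were unbounded, then along a subsequence $m_j$ and $m_j^{-1}$ would converge to points of $\partial G_x$, the second different from $p'$. By the convergence property, $g_j=m_jg_j'$ would converge to the first, contradicting $p\notin\partial G_x$. So $p=mp'$ for some $m\in G_x$, and $\ell(\xi(p))\neq0$.
\end{proof}

\section{Proofs of the corollaries}

\subsection{Doubles and Cyclic Splittings}

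\begin{proof}[Proof of Corollary~\ref{cor:cyclic}]
Put $H=\langle w\rangle$ and $G=\Gamma\ast_H\Gamma$, and let $S=T$ be the Bass--Serre tree. The group $G$ need not be hyperbolic, so we check directly what the proof of~\eqref{eq:gap} uses.

For a transverse group, (F1) holds on the limit set. Every sequence of distinct elements has a subsequence satisfying (F2) for some limit flags $p,q$, and the inverse subsequence satisfies it with $p$ and $q$ exchanged. The action on the limit set is a convergence action, and the stabilizer of each fixed flag $w^\pm$ of $w$ is $H$; see~\cite{DT3}. As $\Gamma$ is torsion-free, no element sends $w^+$ to $w^-$. So $g\{w^+,w^-\}$ is disjoint from $\{w^+,w^-\}$ for $g\in\Gamma\setminus H$.

Let $G$ act on $Z=\End(\R^d)^{\otimes2}$ by $\zeta=\Ad^{\otimes2}$, through the retraction onto $\Gamma$. It preserves the nondegenerate symmetric form
\[b(X\otimes Y,X'\otimes Y')=\tr(XY')\tr(YX'),\]
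and $n(p)=[N_p\otimes N_p]$. Let $\pi_+$ be the projection onto $\xi(w^+)$ along $\ker\xi^*(w^-)$, define $\pi_-$ symmetrically, and put $z=\pi_+\otimes\pi_-$. Then $H$ fixes $z$, and $b(z,z)=0$. By (F1),
\[b(z,n(p))=\tr(\pi_+N_p)\tr(\pi_-N_p)\neq0\qquad\text{for }p\neq w^\pm,\]
\[b(z,\zeta(g)z)=\tr(\pi_+g\pi_-g^{-1})\tr(\pi_-g\pi_+g^{-1})\neq0\qquad\text{for }g\in\Gamma\setminus H .\]

As turns, take an element minimizing $\|\zeta(m)\|$ in each nontrivial double coset $HmH$ of each copy of $\Gamma$. Parts (1) and (3) of Lemma~\ref{lem:turns} hold as before. For part (2), let a sequence of turns $m_j$ have type $(n(p),n(q))$. The lines $n(w^\pm)$ are eigenlines of $\zeta(w)$ with eigenvalues of modulus different from $1$. If $p$ or $q$ were $w^\pm$, multiplying $m_j$ on the corresponding side by $w$ or $w^{-1}$ would decrease its norm for large $j$. So $p,q\neq w^\pm$, and part (2) holds.

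Condition~\eqref{eq:choice} holds with $G'=G$. Then $\dim U=N$, and Lemmas~\ref{lem:gromov} and~\ref{lem:cones} and inequality~\eqref{eq:gap} hold with the same proofs. Since $\gap\tau$ is proper on $\Gamma$, inequality~\eqref{eq:gap} shows that $\gap\theta_x$ is proper on $G$. As $G$ is torsion-free, $\theta_x$ is discrete and faithful. If $\Gamma$ is Anosov, the end of the proof of Lemma~\ref{lem:anosov} shows that $\theta_x$ is Anosov. Finally, $\det\tau=1$ and the distance from $x$ to $gx$ is even, so $\det\theta_x=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:doubles}]
Let $G=\Gamma\ast_H\Gamma$, and let $\iota_1,\iota_2\colon\Gamma\to G$ be the two inclusions. Both images are retracts of $G$, so they are quasiconvex whenever $G$ is hyperbolic.

Suppose that $H$ is quasiconvex, almost malnormal and $\rho$-polar. Then $G$ is hyperbolic by~\cite{BF}, and $H$ is quasiconvex in $G$. The composite of the retraction with $\rho$ is adapted to the Bass--Serre tree. Being infinite and almost malnormal, $H$ is the stabilizer of $\partial H$ in $\Gamma$. Lemma~\ref{lem:separable} and Theorem~\ref{main} show that $G$ is Anosov.

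Conversely, let $\theta\colon G\to\GL(V)$ be Anosov, with limit maps $\xi,\xi^*$. Then $H=\iota_1\Gamma\cap\iota_2\Gamma$ is quasiconvex. Suppose that $g\in\Gamma\setminus H$ and $H\cap g^{-1}Hg$ is infinite, and pick $h$ of infinite order in this intersection. The element $\iota_1(g)^{-1}\iota_2(g)$ commutes with $h$ and is hyperbolic on the tree, while $h$ is elliptic. This gives $\Z^2<G$, which is impossible. So $H$ is almost malnormal.

The representation $\rho=\theta\iota_1\otimes\theta\iota_2$ of $\Gamma$ is Anosov. The flip $F$ of $V\otimes V$ commutes with $\rho(H)$, so $P(A)=\tr(AF)$ is $H$-invariant. Up to a nonzero factor,
\[P(N_p)=\big\langle\xi^*(\iota_1p),\xi(\iota_2p)\big\rangle\big\langle\xi^*(\iota_2p),\xi(\iota_1p)\big\rangle .\]
By (F1) this vanishes only if $\iota_1p=\iota_2p$. That forces $p\in\partial H$, because $\partial(\iota_1\Gamma)\cap\partial(\iota_2\Gamma)=\partial H$.
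\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:splittings}]
The edge groups, and hence the vertex groups, are quasiconvex. So an Anosov representation of $G$ is Anosov on every vertex group. The converse follows from Lemmas~\ref{lem:polar}(1) and~\ref{lem:separable} and Theorem~\ref{main}.
\end{proof}

\subsection{Lattices of Rank One}

Let $X$ be a negatively curved symmetric space, and let $\mathsf G$ be $\isom(X)$ or a connected linear simple group with symmetric space $X$. A representation $\rho$ of a uniform lattice $\Gamma<\mathsf G$ is \emph{standard} if $\rho(\gamma)=\rho_0(\gamma)\rho_c(\gamma)$, where $\rho_0$ is a continuous representation of $\mathsf G$, the representation $\rho_c$ of $\Gamma$ is bounded, and the two images commute.

Fix $o\in X$, and let $k_1\geq\dots\geq k_d$ be the weights of $\rho_0$ on a unit speed transvection. The singular values of $\rho(\gamma)$ are $e^{k_i\,\mathsf{dist}(o,\gamma o)}$, up to bounded factors. Suppose that $\rho$ is unbounded and that $k_1$ has multiplicity $j$. Then $j<d$, and $\wedge^j\rho$ is standard and Anosov. Moreover, for each $\gamma$ of infinite order, $\rho(\gamma)$ has exactly $j$ eigenvalues of maximal modulus.

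\begin{lemma}[Geodesic Subgroups are Polar]\label{lem:geodesic}
Let $\rho$ be standard and Anosov. If $H<\Gamma$ preserves a totally geodesic subspace $Y\subset X$ of positive dimension and acts cocompactly on it, then $H$ is $\rho$-polar.
\end{lemma}
\begin{proof}
Take $o\in Y$. The stabilizer of $Y$ in $\mathsf G$ is $LL_o$, where $L$ is the connected normal subgroup generated by the transvections along $Y$, and $L_o$ is compact. The group $\rho_0(L)$ has finite index in the real points of a connected reductive algebraic group $\mathbf L$. Indeed, it is semisimple if $\dim Y\geq2$, and it is a diagonalizable one-parameter group with commensurable weights if $\dim Y=1$.

Let $p\in\partial X\setminus\partial Y$. By (F2), $N_p$ is a highest weight vector of $\Ad\rho_0$ for the parabolic subgroup fixing $p$. Choose a norm invariant under the stabilizer of $o$. By the Iwasawa decomposition,
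\[\|\Ad\rho_0(g)^{-1}N_p\|=e^{(k_1-k_d)\beta(go)}\|N_p\|\qquad\text{for }g\in L,\]
where $\beta$ is the Busemann function that vanishes at $o$ and decreases towards $p$. Since $p\notin\partial Y$, this function is bounded below on $Y$. So $0$ is not in the closure of the $\mathbf L(\R)$-orbit of $N_p$.

By the Hilbert--Mumford criterion over $\R$~\cite[Corollary 4.3]{Ke}, a real vector at which all invariants of positive degree vanish is sent to $0$ by a real one-parameter subgroup. Hence some such invariant of $\mathbf L$ is nonzero at $N_p$. The algebra of invariants is finitely generated. So, for some $m>0$, the space $I$ of real invariants of degree $m$ has no common zero among the $N_p$, $p\notin\partial Y$.

The compact group $\rho_0(L_o)\overline{\rho_c(\Gamma)}$ normalizes $\mathbf L$, so it acts on $I$ and preserves a scalar product. The sum of the squares of an orthonormal basis of $I$ is the required polynomial.
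\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geodesic}]
Let $Y$ be the lift of $M'$ stabilized by $\pi_1M'$. Distinct translates of $Y$ are disjoint, so no two of them contain a common axis, and $\pi_1M'$ is malnormal. A suitable exterior power of the adjoint representation of $\isom(X)$ is standard and Anosov on $\pi_1M$. Apply Lemma~\ref{lem:geodesic} and Corollary~\ref{cor:doubles}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
An Anosov representation of $G$ is faithful, since $G$ is torsion-free. For the converse we use two consequences of the superrigidity theorems of Corlette~\cite{Co} and Gromov--Schoen~\cite{GS}, for a lattice $\Gamma$ in $\Sp(n,1)$ or $\mathsf F_4^{-20}$. First, if $\Gamma<\GL_d(F)$ with $F$ a finitely generated field, then $F$ has characteristic zero and some real representation of $\GL_d(F)$ is unbounded on $\Gamma$~\cite[Section 3]{CST}. Second, every real representation of $\Gamma$ is standard~\cite[Theorem 3.7]{FH}.

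So if $G$ is linear, it has a real representation $\rho$ that is standard on every vertex group and unbounded on one of them. Each edge group contains an element of infinite order. Counting its eigenvalues of maximal modulus shows that unboundedness and the multiplicity $j$ pass from each vertex group to the adjacent ones. Hence $\wedge^j\rho$ is standard and Anosov on every vertex group. It is adapted to the Bass--Serre tree by Lemmas~\ref{lem:polar}(1) and~\ref{lem:geodesic}. Lemma~\ref{lem:separable} and Theorem~\ref{main} finish the proof.
\end{proof}

\end{document}
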